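\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\IR}{\mathbb R}
\newcommand{\IT}{\mathbb T}
\newcommand{\IE}{\mathbb E}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\be}{\mathbf e}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

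\title{The Method of Reflections and Nonlinear Fluctuating Hydrodynamics for Sedimenting Rigid Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the time evolution of the density fluctuations of $N$ well-mixed rigid spheres of radius $a$ which settle in a periodic Stokes fluid, with their exact many-body interaction. For Brownian spheres with $Na^2\to0$, that is, in containers much smaller than the screening length of Koch and Shaqfeh, we prove that no screening develops. The fluctuations converge to the unique white noise solution of the nonlinear stochastic transport--Stokes equation proposed by Levine, Ramaswamy, Frey and Bruinsma. For vanishing noise, and for non-Brownian spheres in a smaller range of radii, all limit points are white noise solutions of the equation without diffusion. We also show that the nonlinearity speeds up the relaxation of fluctuations by a factor which diverges as the diffusivity tends to zero.
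\end{abstract}

\section{Introduction}

This paper is concerned with $N$ rigid balls $B_i=B_a(X_i)$ in a Stokes fluid which fills the torus $\IT=(\IR/\mathbb Z)^3$. The configuration $X$ belongs to
\[
\Omega=\{X\in\IT^N: |X_i-X_j|>2a \text{ for } i\ne j\}.
\]
Let $H$ be the Hilbert space of divergence free fields in $H^1(\IT;\IR^3)$ with mean zero, normed by $\|v\|^2=(6\pi a)^{-1}\int|\nabla v|^2$. Let $H_X$ be the subspace of fields which are rigid motions on every $B_i$. We write $\bar v(x)$ for the mean of $v$ over $B_a(x)$. Forces $F=(F_1,\dots,F_N)$ acting on the particles generate the flow $u^F\in H_X$ defined by
\begin{equation}\label{stokes}
(u^F,v)=\sum_i F_i\cdot\bar v(X_i)\qquad\text{for all } v\in H_X .
\end{equation}
This is the weak form of the Stokes equations with no-slip conditions on torque-free particles. The units are such that a single sphere in $\IR^3$ has mobility one. The mobility matrix $M(X)$ is given by $(MF)_i=\bar u^F(X_i)$. It is symmetric, positive definite and smooth in $\Omega$.

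Let the unit vector $e$ be the direction of gravity, and set $\be=(e,\dots,e)$, $u=u^{\be}$ and $V=M\be$. In the frame which falls with a single sphere, the particles follow the Markov process with generator
\begin{equation}\label{gen}
\nu_N\dv(M\nabla\,\cdot\,)+\beta\,(V-\be)\cdot\nabla,\qquad \beta=\frac1{6\pi a\sqrt N},
\end{equation}
up to the time of the first contact. Here $\nu_N\ge0$ is the Brownian diffusivity of one sphere, and the value of $\beta$ only fixes the unit of time. The suspension is initially well mixed: the law of $X(0)$ is the normalized Lebesgue measure $\mu$ on $\Omega$.

H\"ofer and Vel\'azquez \cite{HV18} analyzed the Method of Reflections for fixed particles, which screen the flow. A free particle reacts to its neighbours only by a dipole, and they close their paper by asking what screening remains in that case. Our purpose is to answer this question for a settling suspension, in a range of parameters specified below, by determining the limit dynamics of the fluctuation field
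\[
\rho^N_t=\frac1{\sqrt N}\Big(\sum_i\delta_{X_i(t)}-N\Big).
\]

\subsection{The Caflisch--Luke Problem}

We will use the two parameters
\[
\phi=Na^3,\qquad \lambda=Na^2 .
\]
The first is the volume fraction, up to a constant. In a container of side $L$, the second equals $\phi L/a$. Caflisch and Luke \cite{CL85} observed that for independent positions the variance of the settling velocity is of order $\lambda$, so that it grows with the container. Hinch \cite{Hin88} explained this by the convection of heavy and light regions, whose turnover time is the unit of time in \eqref{gen}. It has been debated since then whether the dynamics suppresses these fluctuations. Koch and Shaqfeh \cite{KS91} argued that three-particle encounters screen them beyond the length $a/\phi$. Thus $\lambda$ is also the ratio of the container size to this length.

Levine, Ramaswamy, Frey and Bruinsma \cite{LRFB98} proposed a phenomenological equation for the fluctuations. Its isotropic form is
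\begin{equation}\label{spde}
\partial_t\rho+\dv(\rho v)=\nu\Delta\rho+\sqrt{2\nu}\,\dv\xi,\qquad -\Delta v+\nabla p=\rho e,\quad \dv v=0,
\end{equation}
where $\xi$ is a space-time white noise. In contrast to the usual central limit theorems for particle systems, this equation is nonlinear in the fluctuation.

The rigorous theory has followed two lines. For a given random configuration, Duerinckx and Gloria \cite{DG22}, \cite{DG26} analyzed the mean settling speed and the velocity fluctuations at a fixed time. The dynamics was studied in \cite{JO04}, \cite{Hof18}, \cite{Mec19} and \cite{HS21}. The last three papers derive the transport--Stokes equation as a law of large numbers for inhomogeneous clouds of separated particles. For a homogeneous suspension that limit is trivial, and the fluctuations move on a time scale which is longer by a factor $\sqrt N$. For point vortices, where the interaction is explicit and preserves Lebesgue measure, white noise limits were obtained by Flandoli \cite{Fla18} and by Flandoli and Luo \cite{FL21}. We know of no earlier derivation of \eqref{spde} from rigid particles.

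\subsection{Main Results for the Particle System}

Let $\Gamma$ be the periodic Oseen tensor with mean zero, and let $K=\Gamma e$. Then $v=K*\rho$ in \eqref{spde}, and
\[
\hat K(p)=\frac1{4\pi^2|p|^2}\Big(e-\frac{(p\cdot e)\,p}{|p|^2}\Big),\qquad p\in\mathbb Z^3\setminus\{0\}.
\]
In particular, $K\in L^2(\IT)$ is even and divergence free. We denote by $K^\Lambda$ its truncation to $|p|\le\Lambda$, and by $\IW$ the law of white noise on $\IT$ with the zero mode removed. Test functions $\varphi$ are trigonometric polynomials with mean zero, real unless stated otherwise. The quadratic polynomial
\[
\cB^\Lambda_\varphi(\rho)=\rho\big((K^\Lambda*\rho)\cdot\nabla\varphi\big)
\]
is the double Wiener integral of $K^\Lambda(x-y)\cdot\nabla\varphi(x)$, since this kernel has trace zero. Hence it has a limit $\cB_\varphi$ in $L^2(\IW)$ as $\Lambda\to\infty$.

\begin{definition}\label{def:sol}
A process $(\rho_t)_{t\ge0}$ is a white noise solution of \eqref{spde} if every $\rho_t$ has law $\IW$ and if, for every test function $\varphi$,
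\[
\rho_t(\varphi)-\rho_0(\varphi)-\int_0^t\big(\nu\rho_s(\Delta\varphi)+\cB_\varphi(\rho_s)\big)\,ds
\]
is a continuous martingale with quadratic variation $2\nu t\|\nabla\varphi\|_{L^2}^2$.
\end{definition}

We identify a distribution with its sequence of Fourier coefficients. Convergence of processes refers to locally uniform convergence in time of each coefficient. The radius depends on $N$, and we assume one of the following conditions as $N\to\infty$.

\begin{condition}\label{cond:B}
We have $\nu_N>0$, $\nu_N\to\nu\in[0,\infty)$ and $\lambda^2/\nu_N\to0$.
\end{condition}

\begin{condition}\label{cond:NB}
We have $\nu_N=\nu=0$ and $N^{5/2}a^3|\log a|\to0$.
\end{condition}

For $\nu>0$, Condition \ref{cond:B} just says that $Na^2\to0$. Both conditions allow the capacity density $Na$ to diverge like a power of $N$. No minimal distance is imposed, and under Condition \ref{cond:B} the number of nearly touching pairs may diverge.

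\begin{theorem}\label{thm:B}
Assume Condition \ref{cond:B} and let $T>0$.
\begin{enumerate}
\item[(i)] With probability tending to one, there is no contact up to time $T$. Moreover,
\[
\sup_{t\le T}\|\operatorname{Law}X(t)-\mu\|_{TV}\to0 .
\]
\item[(ii)] The processes $\rho^N$ are tight, and every limit point is a white noise solution of \eqref{spde}. If $\nu>0$, the whole sequence converges in law.
\item[(iii)] For every $t$, the fluid velocity $u$ of the configuration $X(t)$ satisfies $\|\beta u-K*\rho^N_t\|_{L^2(\IT)}\to0$ in probability.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:NB}
The assertions of Theorem \ref{thm:B} also hold under Condition \ref{cond:NB}.
\end{theorem}

By (i) and (iii), the velocity fluctuations keep the size $\beta^{-1}=6\pi\sqrt\lambda$ predicted by Caflisch and Luke for any fixed number of turnover times.

\subsection{Main Results for the Limit Equation}

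\begin{theorem}\label{thm:unique}
For $\nu>0$, white noise solutions of \eqref{spde} are unique in law and are stationary Markov processes.
\end{theorem}

The nonlinearity is invisible at a single time, but it governs the time correlations. Fix $k\in\mathbb Z^3\setminus\{0\}$, let $\varphi_k(x)=\exp(2\pi ik\cdot x)$, and set
\[
\gamma(t)=\IE\big[\rho_t(\varphi_k)\overline{\rho_0(\varphi_k)}\big].
\]
Without the nonlinearity we would have $\gamma(t)=\exp(-4\pi^2|k|^2\nu t)$, and the relaxation time $\int_0^\infty|\gamma|^2\,dt$ would be of order $1/\nu$.

\begin{theorem}\label{thm:relax}
There are $c,C>0$, depending only on $k$ and $e$, such that every white noise solution with $0\le\nu\le1/2$ satisfies
\begin{equation}\label{short}
ct^2\le 1-\operatorname{Re}\gamma(t)\le C(\nu t+t^2)\qquad\text{for } 0\le t\le c .
\end{equation}
If $\nu>0$, then also
\begin{equation}\label{long}
\int_0^\infty|\gamma(t)|^2\,dt\le\frac{C}{\nu\,|\log\nu|}.
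\end{equation}
\end{theorem}

By \eqref{short}, decorrelation sets in at the turnover time however weak the noise is. In physical units this time is proportional to $L^{1/2}$, in agreement with \cite{Hin88} and \cite{LRFB98}.

\subsection{The Main Idea of the Proof}

The measure $\mu$ is not invariant, because $V$ is not divergence free on $\Omega$: two nearby spheres are pushed together by the strain which the others create (cf.\ \cite{BG72}). Moreover, the derivatives of $V$ are singular near contact. For Brownian particles we never estimate these derivatives. Instead, we construct a vector field $W$ on $\Omega$ which is exactly divergence free and whose distance from $V$, measured by the viscous dissipation, is of order $N\phi^2$. By Girsanov's theorem, replacing $V$ by $W$ costs an entropy of order $\beta^2N\phi^2/\nu_N\sim\lambda^2/\nu_N$. This is the origin of Condition \ref{cond:B}.

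To construct $W$, we use a form of the Method of Reflections in which all reflections inside each pair are summed. This writes the flow approximately as a sum of flows with one or two source particles. For each of them, we add the remaining particles one at a time as tracers. Each tracer is carried by an incompressible field which is constant near all earlier particles. The resulting system is triangular, so it preserves volume, and it never presses two spheres together.

\subsection{Plan of the Paper}

Section 2 collects estimates for reflections and for the measure $\mu$. In Section 3 we construct $W$. In Section 4 we prove Theorem \ref{thm:B}, taking uniqueness for granted. Theorems \ref{thm:unique} and \ref{thm:relax} are proved in Section 5. Section 6 contains the changes needed for Theorem \ref{thm:NB}.

\section{The Method of Reflections for Free Particles}

From now on $N$ is large and $\lambda\le1$. Thus $\phi=\lambda a\le a$ and $N\phi^2=\lambda^3\le1$. Constants do not depend on $N$, $a$ or $X$ unless indicated. We write
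\[
\kappa(x)=\min\{1,a/|x|\},\qquad\kappa_{ij}=\kappa(X_i-X_j),
\]
and note that
\begin{equation}\label{sums}
N\int\kappa^2\le C\lambda,\qquad N\int\kappa^3\le C\phi|\log a|,\qquad N\int\kappa^4\le C\phi .
\end{equation}
We also write $|F|_M^2=F\cdot MF=\|u^F\|^2$ and $|Z|_{M^{-1}}^2=Z\cdot M^{-1}Z$. If $w\in H_X$ and $Z_i=\bar w(X_i)$, then $F\cdot Z=(u^F,w)$ for all $F$. Therefore
\begin{equation}\label{mindiss}
|Z|_{M^{-1}}\le\|w\| .
\end{equation}

\subsection{Preliminaries on Cutoffs and Clusters}

\begin{lemma}\label{lem:cut}
For every ball $B_r(x_0)$ with $r\le1/8$, there is a linear operator $\cT$ on vector fields such that $\cT v=v$ in $B_r(x_0)$, the field $\cT v$ is supported in $B_{2r}(x_0)$, and
\[
\|\cT v\|_{L^p}+r\|\nabla\cT v\|_{L^p}\le C\big(\|v\|_{L^p(B_{2r}(x_0))}+r\|\nabla v\|_{L^p(B_{2r}(x_0))}\big),\qquad p=2,\infty .
\]
If $v\in H^1(B_{2r}(x_0))$ is divergence free, then $\cT v\in H$. If $v$ is even about $x_0$, so is $\cT v$.
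\end{lemma}

\begin{proof}
Let $x_0=0$ and let $\chi$ be a radial cutoff for $B_r$ in $B_{2r}$. Set
\[
Av(x)=\int_0^1 t\,v(tx)\times x\,dt,\qquad \cT v=\chi v+\nabla\chi\times Av .
\]
The estimate follows from Minkowski's inequality, because $t^{1-3/p}$ is integrable. If $\dv v=0$, then $\operatorname{curl}Av=v$, and hence $\cT v=\operatorname{curl}(\chi Av)$.
\end{proof}

We fix
\[
m=10,\qquad R_q=10^{m^2(m+1-q)}a\quad(1\le q\le m+1),\qquad D=10R_1 .
\]
The \emph{clusters} of a finite set of labelled points are its connected components when points at distance at most $D$ are joined. A cluster is \emph{small} if it has at most $m$ points. A point is \emph{isolated} if it forms a cluster by itself. We denote by $\cG_0$ the set of $X\in\Omega$ all of whose clusters are small.

Consider a small cluster with $q$ points. There is a least integer $l\ge0$ such that, with $r=10^lR_{q+1}$, no distance between its points lies in $(r,10r]$. Since there are fewer than $m^2$ distances, $r\le R_q$. Being at distance at most $r$ is then an equivalence relation on the cluster. For each class $\alpha$, let $x_\alpha$ be its point with the lowest label, and let $\cT_\alpha$ be the operator of Lemma \ref{lem:cut} for $B_{2r}(x_\alpha)$. The balls $B_{4r}(x_\alpha)$ are disjoint, also for different clusters, and $\cT_\alpha v=v$ within distance $R_{q+1}\ge a$ of the class $\alpha$.

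We measure the local strain by
\[
[v]_x=\Big(\frac1a\int_{B_{2mD}(x)}|\nabla v|^2\Big)^{1/2}.
\]
By Poincar\'e's inequality, divergence free fields $v$ and constant vectors $c$ satisfy
\begin{equation}\label{flatten}
\|\cT_\alpha(c-v)\|\le C\big(|c-\bar v(x_\alpha)|+[v]_{x_\alpha}\big).
\end{equation}

\subsection{Reflections as Orthogonal Projections}

We describe reflections by projections, as in \cite{Luk89} and \cite{HV18}. For a set $S$ of labels, let $H_S\subset H$ consist of the fields which are rigid on $B_i$ for $i\in S$. Let $P_S$ be the orthogonal projection onto $H_S$, and let $Q_S=1-P_S$. The projection onto $H_X$ is denoted by $P$. Estimate \eqref{flatten}, applied to the points of $S$, gives
\begin{equation}\label{Qbound}
\|Q_Sv\|\le C\sum_{i\in S}[v]_{X_i}\qquad\text{for } |S|\le2 .
\end{equation}

For $F\in\IR^3$, let $s_k^F$ be the mean of $6\pi a\,\Gamma(\cdot-y)F$ over $y\in\partial B_k$. Then $(s_k^F,v)=F\cdot\bar v(X_k)$ for $v\in H_k$. Hence the solution of \eqref{stokes} is $P\sum_ks_k^{F_k}$. We have
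\[
|s_k^F(x)|\le C\kappa(x-X_k)|F|,\qquad [s_k^F]_x\le C\kappa(x-X_k)^2|F|,\qquad\|s_k^F\|\le C|F| .
\]
Near the origin, $\Gamma$ differs from the Oseen tensor of $\IR^3$ by a smooth function. By Stokes' solution for a translating sphere, there are therefore divergence free fields $b,b'$ in $B_{2mD}(X_k)$ with
\begin{equation}\label{stokeslaw}
s_k^F=b+b',\qquad b=F\text{ in }B_k,\qquad |b'|+|\nabla b'|\le Ca|F| .
\end{equation}

\begin{lemma}\label{lem:dipole}
Let $|S|\le2$ and $w\in H_S^\perp$. Then
\[
|\bar w(x)|\le C\|w\|\sum_{i\in S}\kappa(x-X_i)^2,\qquad [w]_x\le C\|w\|\sum_{i\in S}\kappa(x-X_i)^3 .
\]
\end{lemma}

\begin{proof}
For a unit vector $F$, we have $F\cdot\bar w(x)=(w,v)$, where $v$ is the mean of $6\pi a\Gamma(\cdot-y)F$ over $y\in B_a(x)$. It satisfies $[v]_y\le C\kappa(x-y)^2$. For $\sigma$ of norm one in $L^2(B_{2mD}(x))$, we have $a^{-1/2}\int\sigma:\nabla w=(w,v)$ with $v=-6\pi a^{1/2}\,\Gamma*\dv\sigma$. Here $\|v\|\le C$, and the decay of $\nabla^2\Gamma$ gives $[v]_y\le C\kappa(x-y)^3$. In both cases $(w,v)=(w,Q_Sv)$, and we apply \eqref{Qbound}.
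\end{proof}

We define the flow of one sphere, the correction for a pair, and the trial flow by
\[
u_k=P_ks_k^e,\qquad w_{jk}=-Q_{\{j,k\}}(u_j+u_k),\qquad u^*=\sum_ku_k+\sum_{j<k}w_{jk}.
\]
Then $Pu^*=u$, and $u_j+u_k+w_{jk}$ is the exact flow of the two spheres alone. By uniqueness, $u_k$ is even about $X_k$ and $w_{jk}$ is even about the midpoint of $X_j$ and $X_k$. In particular, two spheres alone have equal velocities.

Since $u_k=s_k^e-Q_ks_k^e$, Lemma \ref{lem:dipole} yields
\begin{equation}\label{uk}
[u_k]_x\le C\kappa(x-X_k)^2,\qquad |\bar u_k(x)|\le C\kappa(x-X_k),
\end{equation}
and
\begin{equation}\label{ukK}
|\bar u_k(x)-6\pi aK(x-X_k)|\le C\kappa(x-X_k)^2\qquad\text{for }|x-X_k|\ge a .
\end{equation}
Moreover, $\|Q_ks_k^e\|\le Ca$ by \eqref{stokeslaw} and \eqref{flatten}. Thus the constant vector $U=\bar u_k(X_k)$ satisfies $|U-e|\le Ca$.

\begin{lemma}\label{lem:pair}
We have $w_{jk}=-Q_ju_k-Q_ku_j+z_{jk}$, where $z_{jk}\in H_{\{j,k\}}^\perp$ and
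\[
\|Q_ju_k\|+\|w_{jk}\|\le C\kappa_{jk}^2,\qquad\|z_{jk}\|\le C\kappa_{jk}^5 .
\]
\end{lemma}

\begin{proof}
The bound on $Q_ju_k$ follows from \eqref{Qbound} and \eqref{uk}. With $v=u_j+u_k-Q_ju_k-Q_ku_j$, the identity holds for $z_{jk}=-Q_{\{j,k\}}v$. If $|X_j-X_k|\le D$, it suffices that $\|v\|\le C$. Otherwise, we note that $v+Q_ku_j\in H_j$ and $v+Q_ju_k\in H_k$. By \eqref{flatten} and Lemma \ref{lem:dipole}, the distance of $v$ from $H_{\{j,k\}}$ is at most
\[
C[Q_ku_j]_{X_j}+C[Q_ju_k]_{X_k}\le C\kappa_{jk}^5 .\qedhere
\]
\end{proof}

\subsection{Estimates for the Hard Sphere Measure}

For functions of the configuration, $\IE$ denotes the expectation under $\mu$, and $\IE_0[\,\cdot\,]=\IE[1_{\cG_0}\,\cdot\,]$.

\begin{lemma}\label{lem:hs}
Condition $\mu$ on the positions of at most three particles, and call the other particles free. Denote the conditional expectation and variance by $\IE'$ and $\operatorname{Var}'$.
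\begin{enumerate}
\item[(i)] Any $p$ free particles have a joint density bounded by $2^p$.
\item[(ii)] If $f_l$ does not depend on $X_l$, then $\operatorname{Var}'f\le2\sum_{l\ \mathrm{free}}\IE'|f-f_l|^2$.
\item[(iii)] If $g$ has values in a Hilbert space and $\int_\IT g=0$, then $\IE'|\sum_{l\ \mathrm{free}}g(X_l)|^2\le CN\|g\|_{L^2}^2$.
\end{enumerate}
Moreover, if $\lambda\to0$, the law of $\rho^N$ under $\mu$ converges to $\IW$.
\end{lemma}

\begin{proof}
Given all other particles, $X_l$ is uniformly distributed outside the set $O_l=\bigcup_{j\ne l}B_{2a}(X_j)$, whose volume is at most $C\phi\le1/2$. This gives (i).

Moving one other particle changes this conditional law by at most $Ca^3$ in total variation. Hence the matrix of these Dobrushin coefficients has spectral radius $r\le C\phi\le1/2$. By \cite[Theorem 2.1]{Wu06}, the variance is at most $(1-r)^{-1}$ times the sum of the expected one-particle conditional variances. This gives (ii).

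In (iii), the variance is bounded by (i) and (ii). For the mean, we use
\[
|\IE'g(X_l)|\le2\,\IE'\int_{O_l}|g|\le C(a^{3/2}+\phi)\|g\|_{L^2}\le CN^{-1/2}\|g\|_{L^2}.
\]

Finally, let $f=\rho^N(\varphi)$ and $\psi(t)=\IE\exp(itf)$. Then $\psi'(t)=i\sqrt N\,\IE[\varphi(X_1)\exp(itf)]$. Replacing the conditional law of $X_1$ by the uniform one causes an error of at most $C\sqrt N\phi=C\lambda^{3/2}$. Thus $\psi'=-t\|\varphi\|_{L^2}^2\psi+o(1)$ locally uniformly, and the last assertion follows.
\end{proof}

Expectations of sums of powers of the $\kappa_{ij}$ will be estimated by (i) and \eqref{sums} without further comment.

\section{A Volume Preserving Approximation of the Velocities}

\begin{proposition}\label{pro:W}
There is a bounded measurable field $W:\Omega\to\IR^{3N}$ with $\dv W=0$ in the sense of distributions and
\[
\IE_0\Big[|V-W|_{M^{-1}}^2+\|u-u^*\|^2+\sum_i|W_i-\bar u^*(X_i)|^2\Big]\le CN\phi^2 .
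\]
\end{proposition}

We prepare the proof with two lemmas. The first produces velocities from a field, and the second compares such velocities with the true ones.

\subsection{Adding the Particles One at a Time}

An assignment of velocities to a finite set of points is called \emph{coherent} if, in every small cluster with $q$ points, any two points at distance at most $R_q$ have the same velocity. The coherent assignments form a vector space. Each class $\alpha$ then has a common velocity $c_\alpha$. Given a Lipschitz field $v$, we set
\begin{equation}\label{vtilde}
\tilde v=v+\sum_\alpha\cT_\alpha(c_\alpha-v),
\end{equation}
where the sum runs over the classes of all small clusters.

Now let $S$ be a possibly empty set of labels, and let $c\in\IR^3$. We define $\cR_S[v,c]\in\IR^{3N}$ as follows. The particles in $S$ get the velocity $c$. The other particles are added in increasing order. Particle $n$ gets the velocity $\tilde v(X_n)$, where \eqref{vtilde} is formed with the particles already present and their velocities.

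\begin{lemma}\label{lem:R}
The assignment $Z=\cR_S[v,c]$ has the following properties.
\begin{enumerate}
\item[(i)] It is coherent.
\item[(ii)] Let $\cC$ be a small cluster of $X$. The restriction of $Z$ to $\cC$ is a linear function of $(v,c)$ which depends on $S$ only through $S\cap\cC$. For $n\in\cC$,
\[
|Z_n-v(X_n)|\le Ca\sup|\nabla v|+C\max_{j\in S\cap\cC}|c-v(X_j)|,
\]
with the supremum taken within distance $D/2$ of $\cC$. If $n\notin S$ is isolated, then $Z_n=v(X_n)$.
\item[(iii)] Suppose that $v$ and $c$ depend only on the positions in $S$, and let $n\notin S$. Then $Z_n$ is a Lipschitz function of $X_n\in\IT$. If $\dv v=0$, then $\dv_{X_n}Z_n=0$. If $S=\emptyset$, then $|\dv_{X_n}Z_n|\le C\|\nabla v\|_{L^\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that adding a point $x$ preserves coherence. Suppose that the new cluster of $x$ has $q'\le m$ points. Each old cluster contained in it has $q<q'$ points, so that $R_{q'}\le R_{q+1}\le R_q$. Two old points at distance at most $R_{q'}$ lie in the same old cluster, and thus have equal velocities. If $x$ is within $R_{q'}$ of an old point of class $\alpha$, then $\tilde v(x)=c_\alpha$. This proves (i).

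Every cluster which appears during the construction is contained in a cluster of $X$. The corrections in \eqref{vtilde} are supported within distance $4R_1\le D/2$ of their cluster. This gives the first and the last statement in (ii). The estimate follows from Lemma \ref{lem:cut} by induction over the at most $m$ points of $\cC$.

In (iii), the field $\tilde v$ used for particle $n$ does not depend on $X_n$. It is Lipschitz, and it is divergence free if $v$ is. For $S=\emptyset$, its gradient is bounded by Lemma \ref{lem:cut} and by (ii) for the particles $1,\dots,n-1$.
\end{proof}

The velocity $Z_n$ is discontinuous in the positions of the earlier particles. This does no harm, since only its derivative in $X_n$ enters $\dv Z$.

\begin{lemma}\label{lem:trial}
Let $X\in\cG_0$, let $Z$ be coherent, and let $v\in H$ satisfy $Pv=u^F$. Suppose that near each cluster $\cC$ we have $v=b_\cC+y_\cC$ with divergence free $H^1$ fields. Suppose also that $b_\cC$ is rigid on each ball of $\cC$, and that $\bar b_\cC(X_i)$ is the same for all $i\in\cC$. Then
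\[
|MF-Z|_{M^{-1}}^2+\|u^F-v\|^2\le C\sum_\cC\sum_{i\in\cC}\big([y_\cC]_{X_i}^2+|Z_i-\bar v(X_i)|^2\big).
\]
\end{lemma}

\begin{proof}
Let $Z_\alpha$ be the velocity of the class $\alpha$, and set
\[
w=v+\sum_\cC\sum_{\alpha\subset\cC}\cT_\alpha\big(Z_\alpha-\bar b_\cC(x_\alpha)-y_\cC\big).
\]
On $B_i$ with $i\in\cC$, we have $w=b_\cC+Z_i-\bar b_\cC(X_i)$. Hence $w\in H_X$ and $\bar w(X_i)=Z_i$. By \eqref{mindiss}, the left hand side of the assertion is at most
\[
\|u^F-w\|^2+\|u^F-v\|^2=\|w-v\|^2 .
\]
The corrections have disjoint supports, and each is estimated by \eqref{flatten}.
\end{proof}

\subsection{Proof of Proposition \ref{pro:W}}

\emph{Definition of $W$.} Let $\tilde u_k$ be the field \eqref{vtilde} for $v=\bar u_k$ and the single point $X_k$ with velocity $U$. It is even about $X_k$, and it equals $\bar u_k$ outside $B_D(X_k)$. The vector
\[
c_{jk}=\bar w_{jk}(X_j)+\bar u_k(X_j)-\tilde u_k(X_j)
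\]
is bounded, symmetric in $j$ and $k$, and a function of $X_j-X_k$. We define
\[
W=\sum_k\cR_{\{k\}}[\bar u_k,U]+\sum_{j<k}\cR_{\{j,k\}}[\bar w_{jk},c_{jk}] .
\]
This assignment is coherent. Each term is divergence free. For the components $n\notin S$ this is Lemma \ref{lem:R}(iii). For the components in $S$ it holds because $U$ is constant and $c_{jk}$ is invariant under a common translation of $X_j$ and $X_k$.

\emph{The pointwise estimate.} We set
\[
E_{ji}=\Big[\sum_{k\ne i,j}u_k\Big]_{X_j}+\sum_{k\ne i,j}\kappa_{jk}^5,\qquad \Theta_i=\sum_{j\ne i}\kappa_{ij}^3E_{ji},\qquad\Theta_\cC=\sum_{i\in\cC}\Theta_i .
\]
Let $X\in\cG_0$. For every cluster $\cC$ we will find a decomposition $u^*=b_\cC+y_\cC$ as in Lemma \ref{lem:trial} such that
\begin{equation}\label{claim}
[y_\cC]_{X_i}+|W_i-\bar u^*(X_i)|\le C\Theta_\cC\qquad\text{for } i\in\cC .
\end{equation}
Let $y^{(i)}$ be the sum of all $w_{jk}$ with $j<k$ and $j,k\ne i$. By Lemma \ref{lem:pair},
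\[
y^{(i)}=-\sum_{j\ne i}Q_j\sum_{k\ne i,j}u_k+\sum_{j<k,\ j,k\ne i}z_{jk}.
\]
Thus Lemma \ref{lem:dipole} and \eqref{Qbound} give $[y^{(i)}]_{X_i}\le C\Theta_i$.

If $\cC=\{i\}$, then $W_i=\bar u^*(X_i)$. Moreover, $u^*-y^{(i)}=u_i+\sum_{j\ne i}(u_j+w_{ij})$ is rigid on $B_i$. Hence \eqref{claim} holds with $y_\cC=y^{(i)}$.

Now let $|\cC|\ge2$. Then $E_{ji}\le C\Theta_\cC$ for distinct $i,j\in\cC$. If $|\cC|\ge3$, the sum $\sum_k\kappa_{jk}^5$ in $E_{ji}$ is bounded from below, so that
\begin{equation}\label{triple}
1\le C\Theta_\cC\qquad\text{if }|\cC|\ge3 .
\end{equation}
We group the terms of $u^*$ according to the labels which they have in $\cC$:
\[
u^*=u_\cC+y_\emptyset+\sum_{j\in\cC}y_j,\qquad y_j=\sum_{k\notin\cC}w_{jk}.
\]
Here $u_\cC$ contains the terms with all labels in $\cC$, and $y_\emptyset$ those with no label in $\cC$. Let $v=\sum_{k\notin\cC}u_k$. The bound on $E_{ji}$ and \eqref{triple} imply
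\[
[v]_{X_j}+\sum_{k\notin\cC}\kappa_{jk}^5\le C\Theta_\cC\qquad\text{for } j\in\cC .
\]
For $i,j\in\cC$ we have the identities
\[
y_j=-Q_jv+\sum_{k\notin\cC}(z_{jk}-Q_ku_j),\qquad
y_\emptyset=v+y^{(i)}-\sum_{l\in\cC\setminus\{i\}}y_l-\sum_{\{l,k\}\subset\cC\setminus\{i\}}w_{lk}.
\]
Here $[Q_ku_j]_{X_i}\le C\kappa_{jk}^5$. The last sum is empty for a pair and has bounded norm otherwise. Therefore
\[
[y_\emptyset]_{X_i}+\sum_{j\in\cC}[y_j]_{X_i}\le C\Theta_\cC .
\]

We group the terms of $W$ in the same way. For $j\in\cC$ and $k\notin\cC$ we have $c_{jk}=\bar w_{jk}(X_j)$. By the linearity in Lemma \ref{lem:R}(ii), we may sum the fields in each group before applying the estimate of that lemma. Since $a|\nabla\bar y|\le C[y]_{X_i}$ within distance $D/2$ of $\cC$, the terms with $S\not\subset\cC$ contribute at most $C\Theta_\cC$ to $|W_i-\bar u^*(X_i)|$.

It remains to consider $S\subset\cC$. If $\cC=\{i,j\}$, these terms contribute
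\[
U+\tilde u_j(X_i)+c_{ij}=\bar u_\cC(X_i)
\]
to $W_i$. The flow $u_\cC$ is rigid on both balls and gives them equal velocities, so we take $b_\cC=u_\cC$. If $|\cC|\ge3$, these terms and $u_\cC$ are bounded. We then take $b_\cC=0$ and use \eqref{triple}. This proves \eqref{claim}.

\emph{The expectation.} By Lemma \ref{lem:trial} and \eqref{claim}, it suffices to show $\IE\Theta_i^2\le C\phi^2$. We have
\[
\Theta_i^2\le\sum_{j,l\ne i}\kappa_{ij}^3\kappa_{il}^3E_{ji}^2 .
\]
We condition on $X_i,X_j,X_l$. The integral of $\nabla u_k$ over $X_k\in\IT$ vanishes. Thus Lemma \ref{lem:hs}(iii) and \eqref{uk} give $\IE'E_{ji}^2\le C\phi+C\kappa_{jl}^41_{l\ne j}$. Using $2\kappa_{ij}^3\kappa_{il}^3\le\kappa_{ij}^6+\kappa_{il}^6$ for the second term, we conclude
\[
\IE\Theta_i^2\le C\phi\big(\phi+\phi^2|\log a|^2\big)+C\,\IE\sum_{j\ne i}\sum_{l\ne i,j}\kappa_{ij}^6\kappa_{jl}^4\le C\phi^2 .
\]
This completes the proof. \qed

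\section{The Limit for Brownian Particles}

\subsection{The Generator Applied to Linear Statistics}

\begin{proposition}\label{pro:gen}
Assume $\lambda\to0$. Let $f=\rho^N(\varphi)$ and $b_N=\beta(W-\be)\cdot\nabla f$.
\begin{enumerate}
\item[(i)] For every $\Lambda\ge0$,
\[
\limsup_{N\to\infty}\IE_0\big|b_N-\cB_\varphi^\Lambda(\rho^N)\big|^2\le C\|K-K^\Lambda\|_{L^2}^2 .
\]
\item[(ii)] There are bounded fields $Y$ on $\Omega$ with bounded divergence such that
\[
\IE_0|M\nabla f-Y|_{M^{-1}}^2+\IE\big|\dv Y-\rho^N(\Delta\varphi)\big|+\IE_0\big||\nabla f|_M^2-\|\nabla\varphi\|_{L^2}^2\big|\to0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We have $\nabla_if=N^{-1/2}\nabla\varphi(X_i)$, so $|\nabla f|\le C$. By Proposition \ref{pro:W}, replacing $W_i$ by $\bar u^*(X_i)$ causes a mean square error of at most $C\beta^2N\phi^2\le C\lambda^2$. By \eqref{ukK} and Lemmas \ref{lem:dipole} and \ref{lem:pair},
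\[
\bar u^*(X_i)-e=(U-e)+6\pi a\sum_{j\ne i}K(X_i-X_j)+\sum_{j\ne i}r_{ij}+\sum_{j<k,\ j,k\ne i}\bar w_{jk}(X_i).
\]
Here $r_{ij}$ is a function of $X_i-X_j$, and
\[
|r_{ij}|\le C\kappa_{ij}^2,\qquad|\bar w_{jk}(X_i)|\le C\kappa_{jk}^2(\kappa_{ij}^2+\kappa_{ik}^2).
\]
We multiply by $(6\pi aN)^{-1}\nabla\varphi(X_i)$ and sum over $i$. The first term gives $\beta(U-e)\cdot\rho^N(\nabla\varphi)$, which is $O(N^{-1/2})$ in $L^2(\mu)$. The others have mean zero, because $\mu$ is translation invariant and $\int\nabla\varphi=0$.

For the last two terms we use Lemma \ref{lem:hs}(ii), with $f_l$ obtained by omitting all summands which contain the label $l$. With $\sigma_l=\sum_{j\ne l}\kappa_{lj}^2$, the omitted part is at most
\[
\frac C{aN}\Big(\sigma_l+\sigma_l^2+\sum_{j\ne l}\kappa_{lj}^2\sigma_j\Big).
\]
The second moment of $\sigma_j$, conditioned on three particles, is bounded. By the Cauchy--Schwarz inequality, the second moment of the bracket is therefore at most $C\,\IE\sigma_l^2\le C(\lambda^2+\phi)$. The variance is thus at most $C(\lambda^2+\phi)/\lambda=C(\lambda+a)$.

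The remaining term is $N^{-1}\sum_{i\ne j}K(X_i-X_j)\cdot\nabla\varphi(X_i)$. Its part with $K^\Lambda$ equals
\[
\cB^\Lambda_\varphi(\rho^N)-N^{-1/2}K^\Lambda(0)\cdot\rho^N(\nabla\varphi).
\]
The kernel $(K-K^\Lambda)(x-y)\cdot\nabla\varphi(x)$ has integral zero in each variable. By Lemma \ref{lem:hs}(ii) and (iii), its contribution has variance at most $C\|K-K^\Lambda\|_{L^2}^2$.

(ii) We set $F_i=\nabla\varphi(X_i)$, $Z=\cR_\emptyset[\nabla\varphi,0]$ and $Y=N^{-1/2}Z$. By Lemma \ref{lem:R}, $|Z_i-F_i|\le Ca$. Moreover, $\dv_{X_i}Z_i$ is bounded and equals $\Delta\varphi(X_i)$ if $i$ is isolated. The probability that $i$ is not isolated is at most $C\phi$. Hence the second term in the assertion is at most $C\sqrt N\phi\to0$.

We apply Lemma \ref{lem:trial} to $v=\sum_ks_k^{F_k}$. For an isolated particle we take $b_\cC=b$ from \eqref{stokeslaw}, and otherwise $b_\cC=0$. With $v_i=\sum_{k\ne i}s_k^{F_k}$, this gives on $\cG_0$
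\[
|M\nabla f-Y|_{M^{-1}}^2\le\frac CN\sum_i\Big(a^2+|\bar v_i(X_i)|^2+[v_i]_{X_i}^2+1_{\{i\text{ not isolated}\}}\Big).
\]
Since $\Gamma*\nabla\varphi=0$, the integral of $s_k^{F_k}$ over $X_k$ vanishes. By Lemma \ref{lem:hs}(iii), the expectation of the right hand side is at most $C(a^2+\lambda+\phi)\to0$.

Finally, $\nabla f\cdot Y=N^{-1}\sum_i|F_i|^2+O(a)$ is bounded and tends to $\|\nabla\varphi\|_{L^2}^2$ in probability. The last convergence follows from
\[
\big||\nabla f|_M^2-\nabla f\cdot Y\big|\le|\nabla f|_M\,|M\nabla f-Y|_{M^{-1}} .\qedhere
\]
\end{proof}

\subsection{Comparison with a Volume Preserving Process}

In the rest of this section we assume Condition \ref{cond:B}. Let $d(X)$ be the least diameter of a set of $m+1$ centers, and let $h(X)=\min_{i\ne j}|X_i-X_j|-2a$ be the least gap. For a small $\eps=\eps(N)>0$, to be fixed below, set
\[
\cG=\{X\in\Omega: d>mD,\ h>\eps^2\}.
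\]
This open set is contained in $\cG_0$, and its closure is a compact subset of $\Omega$. Let $\tau$ be the exit time from $\cG$. Let $\mathbb P$ be the law of the process \eqref{gen} stopped at $\tau$, and let $\IQ$ be the corresponding law with $V$ replaced by $W$. The latter is well defined by Girsanov's theorem, because $W$ is bounded and $M$ is uniformly elliptic on $\cG$.

\begin{proposition}\label{pro:Q}
Under $\IQ$, the law of $X(t)$ on $\{t<\tau\}$ has a density $p_t\le1$ with respect to $\mu$. If $\eps$ is small enough, then
\[
\IQ(\tau\le T)\le C(1+T)a,\qquad \|\mathbb P-\IQ\|_{TV}\le C\lambda\sqrt{T/\nu_N},
\]
where the total variation is taken on paths up to time $T$.
\end{proposition}

\begin{proof}
The density is the weak solution in $H^1_0(\cG)$ of
\[
\partial_tp=\nu_N\dv(M\nabla p)-\beta\dv\big(p(W-\be)\big),\qquad p_0=1 .
\]
Since $\dv W=0$, testing with $(p-1)_+$ and with $p$ gives
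\[
p\le1,\qquad 2\nu_N\int_0^T\IE|\nabla p|_M^2\,dt\le1 .
\]
By Proposition \ref{pro:W}, the relative entropy of $\IQ$ with respect to $\mathbb P$ is
\[
\frac{\beta^2}{4\nu_N}\int_0^T\IE\big[p_t\,|V-W|_{M^{-1}}^2\big]\,dt\le \frac{CT\lambda^2}{\nu_N}.
\]
Pinsker's inequality gives the second estimate.

For the exit probability, we need the lubrication bound
\begin{equation}\label{lub}
|\nabla h|_M^2\le C(a)\,h\qquad\text{for } h\le a/4
\end{equation}
(cf.\ \cite{Sta04}). To see it, let $w\in H_X$, and let $\dot h$ be the normal relative velocity which it gives to the two closest balls. Subtract from $w$ the rigid motion of one of them. Consider the part of the gap within distance $r\le\sqrt{ah}$ of the axis. Its height is at most $Ch$, and the flux through its lateral boundary has modulus $\pi r^2|\dot h|$. We integrate in $r$ and use Poincar\'e's inequality across the gap, to find
\[
(ah)^{3/2}|\dot h|\le C(ah^2)^{1/2}\,h\,\|\nabla w\|_{L^2}.
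\]
This is \eqref{lub}.

The Lipschitz function
\[
\zeta=\min\Big\{1,\ \Big(\frac d{mD}-1\Big)_+,\ \Big(2-\frac{\log h}{\log\eps}\Big)_+\Big\}
\]
vanishes outside $\cG$, so it belongs to $H_0^1(\cG)$. We have $\mu(d\le2mD)\le CN\phi^m$. We also have $|\nabla d|_M\le C$, since $|F|_M\le C\sum_i|F_i|$. By \eqref{lub}, the last entry of the minimum contributes at most $C(N,a)/|\log\eps|$ to $\IE|\nabla\zeta|_M^2$. For small $\eps$ we therefore get
\[
\IE(1-\zeta)\le CN\phi^{10},\qquad\IE|\nabla\zeta|_M^2\le Ca^{-2}N\phi^{10}.
\]
Furthermore, $\be\cdot\nabla\zeta=0$, and $|V|_{M^{-1}}=|\be|_M\le CN$ implies $\IE_0|W|_{M^{-1}}^2\le CN^2$. Testing the equation with $\zeta$ yields
\[
\IQ(\tau\le T)\le1-\IE[p_T\zeta]\le\IE(1-\zeta)+C\big(\sqrt{\nu_NT}+\beta NT\big)\big(\IE|\nabla\zeta|_M^2\big)^{1/2}.
\]
Since $N\le a^{-2}$ and $\phi\le a$, the right hand side is at most $C(1+T)a$.
\end{proof}

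The term $\dv(M\nabla f)$ in It\^o's formula contains derivatives of $M$. We remove them by a time average, using the forward-backward martingale argument of \cite{LZ88} (see also \cite{KV86}).

\begin{lemma}\label{lem:KV}
Let $Z$ be a bounded field with bounded divergence in a neighbourhood of $\overline\cG$. Then
\[
\IE^{\IQ}\Big[1_{\tau>T}\sup_{t\le T}\Big|\nu_N\int_0^t\dv Z(X(s))\,ds\Big|^2\Big]\le C\nu_NT\,\IE\big[1_\cG|Z|_{M^{-1}}^2\big].
\]
\end{lemma}

\begin{proof}
By mollification and $p_t\le1$, we may assume that $Z$ is smooth. For $t<\tau$, we have the Stratonovich identity
\[
\int_0^tM^{-1}Z\circ dX=\cM_t+\int_0^t\big(\nu_N\dv Z+\beta Z\cdot M^{-1}(W-\be)\big)\,ds,
\]
where $\cM$ is a martingale with quadratic variation $2\nu_N\int_0^{t\wedge\tau}|Z|_{M^{-1}}^2\,ds$. Since $\dv W=0$, the adjoint of the killed semigroup is obtained by changing the sign of $\beta$. Hence time reversal on $[0,T]$ maps $\IQ(\,\cdot\,;\tau>T)$ to the same measure with $-\beta$ in place of $\beta$. The Stratonovich integral changes sign under time reversal. Adding the two identities gives, on $\{\tau>T\}$,
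\[
2\nu_N\int_0^t\dv Z\,ds=-\cM_t-(\hat\cM_T-\hat\cM_{T-t}),
\]
where $\hat\cM$ is the martingale of the reversed path. The marginals of both killed processes are bounded by $\mu$, so Doob's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

Assertion (i) follows from Proposition \ref{pro:Q}, because $\IE|1-p_t|=\IQ(\tau\le t)$. By the same proposition, it suffices to prove (ii) for the stopped process under $\IQ$.

We apply It\^o's formula to $f=\rho^N(\varphi)$. Then we use Lemma \ref{lem:KV} with $Z=M\nabla f-Y$, together with Proposition \ref{pro:gen}(ii). Uniformly in $t\le T$ and in probability, this gives
\begin{equation}\label{ito}
\rho^N_t(\varphi)=\rho^N_0(\varphi)+\int_0^{t\wedge\tau}\big(\nu_N\rho^N_s(\Delta\varphi)+b_N(X(s))\big)\,ds+\cM^N_t+o(1).
\end{equation}
Here $\cM^N$ is a continuous martingale, whose quadratic variation $2\nu_N\int_0^{t\wedge\tau}|\nabla f|_M^2\,ds$ tends to $2\nu t\|\nabla\varphi\|_{L^2}^2$ in $L^1$. Thus $\cM^N$ is bounded in $L^2$ and converges in law to a Brownian motion with this variance.

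The integrand in \eqref{ito} is bounded in $L^2$. This follows from $p_t\le1$, Lemma \ref{lem:hs}(iii) and Proposition \ref{pro:gen}(i) with $\Lambda=0$. Hence $\rho^N(\varphi)$ is tight.

Let $(\rho,\cM)$ be a joint limit point. Each $\rho_t$ has law $\IW$ by (i) and Lemma \ref{lem:hs}. By uniform integrability, the increments of $\cM$ are orthogonal to bounded functions of the past of $\rho$. The function $\cB_\varphi^\Lambda$ depends continuously on finitely many Fourier coefficients. Therefore \eqref{ito}, Proposition \ref{pro:gen}(i) and Fatou's lemma give
\[
\IE\Big|\rho_t(\varphi)-\rho_0(\varphi)-\int_0^t\big(\nu\rho_s(\Delta\varphi)+\cB_\varphi^\Lambda(\rho_s)\big)\,ds-\cM_t\Big|\le Ct\|K-K^\Lambda\|_{L^2}.
\]
Letting $\Lambda\to\infty$ shows that $\rho$ is a white noise solution. For $\nu>0$, the whole sequence converges by Theorem \ref{thm:unique}.

By (i), it suffices to prove (iii) under $\mu$ and on $\cG_0$. We write
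\[
u-\beta^{-1}K*\rho^N=(u-\bar u)+(\bar u-\bar u^*)+\sum_k\big(\bar u_k-6\pi aK(\cdot-X_k)\big)+\sum_{j<k}\bar w_{jk}
\]
and estimate $\IE_0\|\cdot\|_{L^2}^2$ for each term.
\begin{itemize}
\item We have $\|u-\bar u\|_{L^2}^2\le Ca^3\|\sum_ks_k^e\|^2\le Ca^3\sum_{j,k}\kappa_{jk}$, which gives $C(\phi+\lambda^2)$.
\item The second term gives $CaN\phi^2$, by Proposition \ref{pro:W}.
\item The third gives $C\phi$, by \eqref{uk}, \eqref{ukK} and Lemma \ref{lem:hs}(iii).
\item The fourth is bounded at $x$ by $C\sum_j\kappa(x-X_j)^2\sigma_j$. As in the proof of Proposition \ref{pro:gen}, it gives $C(\lambda^2+\phi)$.
\end{itemize}
All four bounds are $o(\lambda)=o(\beta^{-2})$. \qed

\section{The Limit Equation}

We work with the Wiener chaos decomposition of $L^2(\IW)$, as Gubinelli and Perkowski \cite{GP20} did for the stochastic Burgers equation. In this section, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\IW)$.

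\subsection{The Generator and the Proof of Theorem \ref{thm:unique}}

Let $\cP$ be the space of polynomials in finitely many Fourier coefficients. Let $I_n(f)$ denote the $n$-fold Wiener integral. For symmetric $f$ with mean zero in each variable, $\|I_n(f)\|^2=n!\|f\|_{L^2}^2$. We set
\[
\cS I_n(f)=I_n(\Delta f),\qquad\|\Phi\|_{\pm1}=\|(-\cS)^{\pm1/2}\Phi\|,\qquad\cL=\nu\cS+\cA,
\]
where $\cA$ is the derivation on $\cP$ with $\cA\rho(\varphi)=\cB_\varphi$. By It\^o's formula, for every white noise solution and every $\Phi\in\cP$,
\begin{equation}\label{mart}
\Phi(\rho_t)-\int_0^t\cL\Phi(\rho_s)\,ds\quad\text{is a martingale.}
\end{equation}

\begin{lemma}\label{lem:A}
The operator $\cA$ is skew-symmetric on $\cP$, and $\cA=\cA_++\cA_-$ with
\begin{align*}
\cA_+I_n(f)&=n\,I_{n+1}\big(K(x-y)\cdot\nabla_xf(x,\cdot)\big),\\
\cA_-I_n(f)&=n(n-1)\,I_{n-1}\Big(\int K(x-y)\cdot\nabla_xf(x,y,\cdot)\,dy\Big).
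\end{align*}
Moreover, $\|\cA_\pm\Phi\|\le Cn\|\Phi\|_1$ for $\Phi$ in the $n$-th chaos.
\end{lemma}

\begin{proof}
We multiply $\cB_\varphi=I_2(K(x-y)\cdot\nabla\varphi(x))$ by the derivative of $I_n(f)$ in the direction $\varphi$, and sum over an orthonormal basis. In the product formula for Wiener integrals, the term without contraction is $\cA_+$, and the contraction of $y$ alone is $\cA_-$. The terms in which $x$ is contracted vanish. Indeed, by the symmetry of $f$, they contain the factor
\[
\int K(x-y)\cdot(\nabla_1f)(x,x,\cdot)\,dx=\frac12\int K(x-y)\cdot\nabla_x\big(f(x,x,\cdot)\big)\,dx=0 .
\]
Integration by parts gives $\langle\cA_+\Phi,\Psi\rangle=-\langle\Phi,\cA_-\Psi\rangle$. The estimate follows from $K\in L^2$ and $\|I_n(f)\|_1^2=n\cdot n!\|\nabla_1f\|_{L^2}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We show that $(1-\cL)\cP$ is dense, by an argument of graded sector type (cf.\ \cite{SVY00}). Let $\Psi\in\cP$ have degree $n_0$, and let $\Pi$ be the projection onto the chaoses of order at most $p$, where $p>n_0$. By Lemma \ref{lem:A} and the Lax--Milgram theorem, there is $\Phi=\sum_{n\le p}\Phi_n$ in the domain of $\cS$ with
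\[
(1-\nu\cS-\Pi\cA)\Phi=\Psi,\qquad\nu\|\Phi\|_1^2\le\|\Psi\|^2 .
\]
Approximating $\Phi$ by its Fourier truncations, we see that $\Psi-\cA_+\Phi_p$ lies in the closure of $(1-\cL)\cP$.

Let $t_n=\sum_{j\ge n}\|\Phi_j\|_1^2$. For $n_0<n\le p$, we test the equation with $\sum_{j\ge n}\Phi_j$. By skew-symmetry and $\|\Phi_n\|\le n^{-1/2}\|\Phi_n\|_1$,
\[
\nu t_{n+1}\le\nu t_n\le|\langle\cA_+\Phi_{n-1},\Phi_n\rangle|\le C\sqrt n\,(t_{n-1}-t_{n+1}).
\]
Iteration gives $t_p\le C\exp(-c\sqrt p)$, with constants which depend on $\nu$ and $\Psi$ but not on $p$. Hence $\|\cA_+\Phi_p\|\le Cp\sqrt{t_p}\to0$ as $p\to\infty$, and the density follows.

Since $\cL$ is dissipative, its closure generates a contraction semigroup on $L^2(\IW)$. Since every $\rho_t$ has law $\IW$, property \eqref{mart} extends to the domain of the closure. This implies
\[
\IE\big[\Phi(\rho_{s+t})\,\big|\,\rho_r,\ r\le s\big]=\big(\exp(t\cL)\Phi\big)(\rho_s),
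\]
which determines all finite-dimensional distributions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:relax}}

Let $\Phi=\rho(\varphi_k)$. Then $2(1-\operatorname{Re}\gamma(t))=\IE|\Phi(\rho_t)-\Phi(\rho_0)|^2$, and the upper bound in \eqref{short} follows from Definition \ref{def:sol}. This bound holds for each Fourier coefficient, and $\cB_{\varphi_k}$ is a limit of polynomials. Hence $\cL\Phi(\rho_s)\to\cL\Phi(\rho_0)$ in $L^2$ as $s\to0$, uniformly over all solutions with $\nu\le1/2$. Therefore
\[
\IE\big[(\Phi(\rho_t)-\Phi(\rho_0))\,\overline{\cL\Phi(\rho_0)}\big]=t\big(\|\cL\Phi\|^2+o(1)\big).
\]
We have $\|\cL\Phi\|\ge\|\cB_{\varphi_k}\|>0$, since $k\cdot K$ does not vanish identically. The Cauchy--Schwarz inequality now gives the lower bound.

For \eqref{long} we use a test function in the second chaos, in the spirit of the variational bounds of \cite{LQSY04}. For $\Psi$ with mean zero, set $\gamma_\Psi(t)=\langle\exp(t\cL)\Phi,\Psi\rangle$, so that $\gamma=\gamma_\Phi$. The energy inequality $2\nu\int_0^\infty\|\exp(t\cL)\Phi\|_1^2\,dt\le1$ implies
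\begin{equation}\label{energy}
\|\gamma_\Psi\|_{L^2(0,\infty)}\le\nu^{-1/2}\|\Psi\|_{-1}.
\end{equation}
In particular, we may assume that $\nu$ is small. For $\Psi\in\cP$, we have $\gamma_\Psi'=\gamma_{(\nu\cS-\cA)\Psi}$.

Let $J=|\log\nu|$, $p_0=\nu^{-1/4}$ and $p_1=\nu^{-1/2}$. We choose $\Psi=I_2(g)$ with
\[
g(x,y)=\big(\varphi_k(x)+\varphi_k(y)\big)\psi(x-y),\qquad\hat\psi(p)=\frac{|p|}J\,k\cdot\hat K(p)\,1_{p_0\le|p|\le p_1}.
\]
Since $|\hat\psi(p)|\le C/(J|p|)$, we have
\[
\|\Psi\|_{-1}\le Cp_0^{-1/2}=C\nu^{1/8},\qquad\nu\|\cS\Psi\|_{-1}\le C\nu p_1^{3/2}=C\nu^{1/4}.
\]
By Lemma \ref{lem:A}, $\cA_-\Psi=c_\nu\Phi$, where
\[
c_\nu=4\pi i\sum_p\hat\psi(p)\,k\cdot\big(\hat K(p)+\hat K(p-k)\big)=\frac{8\pi i}J\sum_{p_0\le|p|\le p_1}|p|\,\big(k\cdot\hat K(p)\big)^2+o(1).
\]
The last summand is nonnegative, homogeneous of degree $-3$ and not identically zero. Thus $|c_\nu|\ge c>0$.

Next, using $\nabla_xg+\nabla_yg=2\pi ik\,g$, we write
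\[
\cA_+\Psi=I_3\big(\dv_xb+2\pi i\,k\cdot K(y-z)\,g\big),\qquad b=\big(K(x-z)-K(y-z)\big)g(x,y).
\]
Looking at the frequency of $x$ alone, we see that the second term has $\|\cdot\|_{-1}$ norm at most $Cp_0^{-1/2}$. The norm of the first is at most $C\|b\|_{L^2}$, and by Plancherel's identity
\[
\|b\|_{L^2}^2\le4\sum_q|\hat K(q)|^2\sum_p|\hat\psi(p-q)-\hat\psi(p)|^2 .
\]
The inner sum is at most $4\|\psi\|_{L^2}^2\le CJ^{-2}p_1$. It is also at most $CJ^{-2}|q|$. To see this, we use the bound on $\hat\psi$ for $|p|\le2|q|$ and for $p$ within distance $|q|$ of the spheres $|p|=p_0$ and $|p|=p_1$. For all other $p$, the difference is at most $C|q|/(J|p|^2)$. Hence
\[
\|b\|_{L^2}^2\le CJ^{-2}\sum_{q\ne0}|q|^{-4}\min\{|q|,p_1\}\le CJ^{-1}.
\]

We have shown that
\[
\overline{c_\nu}\,\gamma=-\gamma_\Psi'+\gamma_\Xi,\qquad \Xi=\nu\cS\Psi-\cA_+\Psi,\qquad\|\Xi\|_{-1}\le CJ^{-1/2}.
\]
We average this identity over $[t,t+\delta]$. Since $\|\gamma'\|_{L^2}\le C\nu^{-1/2}$ by \eqref{energy}, we obtain
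\[
\|\gamma\|_{L^2}\le\delta\|\gamma'\|_{L^2}+\frac C\delta\|\gamma_\Psi\|_{L^2}+C\|\gamma_\Xi\|_{L^2}\le C\nu^{-1/2}\big(\delta+\delta^{-1}\nu^{1/8}+J^{-1/2}\big).
\]
The choice $\delta=\nu^{1/16}$ gives \eqref{long}. \qed

\section{Adaptation to Non-Brownian Particles}

Without noise, Girsanov's theorem is not available. We replace Proposition \ref{pro:Q} by Liouville's formula, and estimate $\dv V$ by the full series of reflections. For the convergence of this series for separated particles, see also \cite{Hof21}.

Assume Condition \ref{cond:NB}, and recall that $\sigma_i=\sum_{j\ne i}\kappa_{ij}^2$. For a small constant $\eps>0$, independent of $N$, we now set
\[
g=\eps^{-3}\sum_i\sigma_i^3,\qquad\cG=\{X\in\Omega:g<1\}.
\]
In $\cG$ we have $\sigma_i<\eps$ for all $i$. In particular, all distances exceed $10mD$ if $\eps$ is small.

\begin{lemma}\label{lem:div}
If $\eps$ is small enough, then in $\cG$
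\[
|\dv V|\le\frac Ca\sum_{j,k,l\ \mathrm{distinct}}\kappa_{jk}^2\kappa_{jl}^3,\qquad
|V_i-V_j|\le\frac C{\kappa_{ij}}\sum_{l\ne i,j}(\kappa_{il}^2+\kappa_{jl}^2).
\]
\end{lemma}

\begin{proof}
By \eqref{Qbound} and Lemma \ref{lem:dipole}, $\|Q_iQ_j\|\le C\kappa_{ij}^3$. Hence the series
\begin{equation}\label{series}
\sum_{n\ge0}(-1)^n\sum_{i_0,\dots,i_n}Q_{i_n}\cdots Q_{i_1}u_{i_0},
\end{equation}
taken over paths with distinct consecutive labels, converges absolutely in $H$. When we apply $Q_i$, its terms cancel in pairs, apart from $Q_iu_i=0$. So the sum lies in $H_X$. Its image under $P$ is $u$, and therefore it equals $u$. Restricted to two labels, the same series gives the flow of these two spheres alone.

The velocity $V_i$ is the mean of \eqref{series} over $B_i$. Let $\theta_x$ denote translation by $x$, and write $Q_j=\theta_{X_j}Q\theta_{-X_j}$ and $u_j=\theta_{X_j}u^\circ$. For $n\ge1$, a term of $V_i$ is a product of the factors
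\[
Q\theta_{X_{i_0}-X_{i_1}}u^\circ,\qquad Q\theta_{X_{i_{s-1}}-X_{i_s}}Q\quad(2\le s\le n),\qquad v\mapsto\overline{Qv}(X_i-X_{i_n}).
\]
Their norms are at most $C\kappa_{i_0i_1}^2$, $C\kappa_{i_{s-1}i_s}^3$ and $C\kappa_{ii_n}^2$, respectively. The last factor is constant if $i=i_n$. The fields $u^\circ$ and $Qv$ locally solve the homogeneous Stokes equations away from their ball. By interior regularity, the derivative of each factor obeys the same bound multiplied by $C/a$.

We sort the terms of $\dv V=\sum_i\dv_{X_i}V_i$. Those in which $i,i_0,\dots,i_n$ take at most two values sum to zero, because two spheres alone have a common velocity which depends only on their relative position. Among the others, the terms with $i\notin\{i_0,\dots,i_n\}$ vanish, because the flow is incompressible.

In each remaining term, $i$ lies on the path, and the path has at least three labels. It alternates between two labels $j,k$ until it first visits a third label $l$. These steps supply the factor $\kappa_{jk}^2(\kappa_{jl}^3+\kappa_{kl}^3)$. Each of the other $n-2$ steps contributes at most $C\eps$ after summation. The choices of $i$, of the differentiated factor and of the first visit to $l$ cost a power of $n$. Summation over $n$ gives the first estimate.

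In $V_i-V_j$, the paths inside $\{i,j\}$ cancel. For $l\ne i,j$, estimate \eqref{uk} gives
\[
|\bar u_l(X_i)-\bar u_l(X_j)|\le C\kappa_{ij}^{-1}(\kappa_{il}^2+\kappa_{jl}^2).
\]
Here we use the gradient bound if $\kappa_{ij}\ge2\max\{\kappa_{il},\kappa_{jl}\}$, and the bound on $\bar u_l$ otherwise. A longer path which is not inside $\{i,j\}$ has a last label $l\ne i,j$. The factor which follows it is at most $C(\kappa_{il}^2+\kappa_{jl}^2)$, and the other steps form a geometric series. This gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NB}]
Let $\eta=N^{5/2}a^3|\log a|$. By Lemma \ref{lem:div},
\[
\beta\,\IE\big[1_\cG|\dv V|\big]\le C\beta a^{-1}N\lambda\phi|\log a|\le C\eta .
\]
Along a trajectory in $\cG$, the same lemma gives
\[
\Big|\frac d{dt}g(X(t))\Big|\le\frac{C\beta}a\sum_{i,j,l\ \mathrm{distinct}}\sigma_i^2\,\kappa_{ij}^2(\kappa_{il}^2+\kappa_{jl}^2).
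\]
Conditioned on $X_i,X_j,X_l$, we have $\IE'\sigma_i^2\le C(\kappa_{ij}^4+\kappa_{il}^4+\lambda^2+\phi)$. Thus the $\mu$-expectation of the right hand side is at most $C\beta a^{-1}N(\lambda^4+\lambda\phi)\le C\eta$. Also, $\IE g\le CN(\lambda^3+\phi)\le C\eta$.

Let $\tau$ be the first time at which $X(t)\notin\cG$ or $\beta\int_0^t|\dv V|\,ds\ge\sqrt\eta$. By Liouville's formula, the law of $X(t)$ on $\{t<\tau\}$ is at most $\exp(\sqrt\eta)\,\mu$. The three estimates above and Markov's inequality then show that $\tau\le T$ has probability at most $C(1+T)\sqrt\eta$. This proves assertion (i) of Theorem \ref{thm:B}.

For $f=\rho^N(\varphi)$, Propositions \ref{pro:W} and \ref{pro:gen}(ii) give
\[
\beta\,\IE_0|(V-W)\cdot\nabla f|\le\beta\big(\IE_0|V-W|_{M^{-1}}^2\big)^{1/2}\big(\IE_0|\nabla f|_M^2\big)^{1/2}\le C\lambda\to0 .
\]
Hence \eqref{ito} holds with $\nu_N=0$ and $\cM^N=0$. The rest of Section \ref{sec:proofB} applies unchanged, with the bound $2$ on the density in place of $p_t\le1$.
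\end{proof}

\section{Conclusions}

We have derived a closed nonlinear equation for the density fluctuations of a settling suspension from the exact dynamics of rigid spheres. In the regimes considered, the induced dipoles produce no screening. The positions remain uniformly distributed, and the fluctuations are transported by the flow which they generate.

Our results do not cover containers of the size of the Koch--Shaqfeh length or larger, and in particular not a fixed volume fraction. There the bound on the entropy in Proposition \ref{pro:Q} is no longer small, and one would have to correct $\mu$ by the distortion of close pairs. We also make no claim about the stationary state at fixed $N$. For non-Brownian spheres, Condition \ref{cond:NB} comes from excluding close encounters and is probably not optimal.

Two questions remain open for the limit equation. We do not know whether the limit is unique for $\nu=0$. The scaling arguments of \cite{Hin88} and \cite{LRFB98} suggest that the relaxation time in \eqref{long} stays bounded as $\nu\to0$, which is much stronger than the logarithmic gain proved here.

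\end{document}
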